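# Anomalous Dissipation and Regularization for Inhomogeneous Transport Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a passive scalar carried by an incompressible, white-in-time velocity field of spatial regularity $\alpha\in(0,1)$. Anomalous regularization for such fields has so far been proved under translation invariance. We replace all symmetry assumptions by a two-point ellipticity condition. On every closed manifold, the mean energy dissipated up to time $r^2/(\kappa+r^{2\alpha})$ is shown to be comparable, uniformly in the diffusivity $\kappa$, to the structure function of the initial datum at scale $r$. This yields anomalous dissipation, the endpoint regularity $1-\alpha$ at each fixed time, and the two-sided Obukhov–Corrsin law without logarithmic loss. Anomalous dissipation and time-integrated endpoint regularization are also proved in bounded Lipschitz domains with no-slip walls.

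## 1. Introduction and Main Results

Does a rough random flow need any symmetry in order to dissipate and smooth the scalar that it carries? In Kraichnan's model [K] the velocity is Gaussian, white in time, homogeneous and isotropic, and two effects survive as the molecular diffusivity tends to zero. The scalar keeps losing energy (*anomalous dissipation*), and it gains $1-\alpha$ derivatives (*anomalous regularization*).

The first effect was analyzed in [BGK], in [LR] on Euclidean spaces and spheres, and in [R1] on the torus. The second was proved on $\mathbb R^n$ in [GGM, DGP] and on the torus in [R2]. See [GLP, LT] for active scalars, and [FM] for a particular kinematic model that is not white in time. The proofs of regularization for white noise use translation invariance, either through Fourier analysis or by reducing the two-point function to a function of $x-y$. This excludes general curved spaces, walls, and flows whose statistics vary from place to place. As far as we know, the question has remained open in all these situations. In this paper we answer it for incompressible noises that are elliptic at the two-point level.

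Throughout, $n\ge2$, and $M$ is either a closed connected Riemannian manifold of dimension $n$ or a bounded connected Lipschitz domain in $\mathbb R^n$. We write $d(x,y)$ for the geodesic or the Euclidean distance, respectively. The norm of $L^2(M)$ is $\|\cdot\|$, and $\bar f$ is the mean of $f$. Let $\sigma_1,\sigma_2,\dots$ be continuous vector fields with
$$\sup_x\sum_k|\sigma_k(x)|^2<\infty,\qquad \int_M\sigma_k\cdot\nabla\varphi\,dx=0\quad\text{for all }\varphi\in C^1(\overline M),$$
and let $W^k$ be independent Brownian motions. For $\kappa\in(0,1]$ and $f\in L^2(M)$, consider
$$d\theta_t+\sum_k\sigma_k\cdot\nabla\theta_t\circ dW^k_t=\kappa\Delta\theta_t\,dt,\qquad\theta_0=f.\tag{1.1}$$
With $a=\sum_k\sigma_k\otimes\sigma_k$, this means that for every $\varphi\in H^1(M)$,
$$d\langle\theta_t,\varphi\rangle=-\big\langle(\kappa+\tfrac12a)\nabla\theta_t,\nabla\varphi\big\rangle dt-\sum_k\langle\sigma_k\cdot\nabla\theta_t,\varphi\rangle\,dW^k_t .$$
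In particular, a wall is insulating. By [LiR, Chapter 4] there is a unique variational solution. It has mean $\bar f$, and Itô's formula gives, almost surely,
$$\|\theta_t\|^2+2\kappa\int_0^t\|\nabla\theta_s\|^2ds=\|f\|^2.\tag{1.2}$$

The mean energy loss is a non-local Dirichlet form of the initial datum. This fluctuation–dissipation relation is known (see [BGK, LR, DE]), and we use it in the following form.

**Proposition 1.1.** *For every $t>0$ there is a bounded, continuous, symmetric kernel $q_t\ge0$ on $M\times M$ with $\int q_t(x,y)\,dy=1$ for a.e. $x$, such that*
$$D_t(g):=\frac12\iint(g(x)-g(y))^2q_t(x,y)\,dx\,dy$$
*satisfies*
$$\mathbb E\|\theta_s\|^2-\mathbb E\|\theta_{s+t}\|^2=\mathbb E\,D_t(\theta_s),\qquad s\ge0.\tag{1.3}$$

Our aim is to compare $D_t$ with an explicit form. For $r>0$, define the structure function and the associated time scale by
$$S_r(g)=r^{-n}\iint_{d(x,y)<r}(g(x)-g(y))^2\,dx\,dy,\qquad T(r)=\frac{r^2}{\kappa+r^{2\alpha}}.$$
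Note that $T(r)\le r^{2-2\alpha}$, and that $L^{2-2\alpha}T(r)\le T(Lr)\le L^2T(r)$ for $L\ge1$.

### 1.1 Main Results

We begin with closed manifolds. Fix $\alpha\in(0,1)$. For $\xi\in T_xM$ and $\eta\in T_yM$, let $\Pi\eta$ be the parallel transport of $\eta$ to $x$ along a minimizing geodesic. We assume that, for some $\Lambda\ge1$ and all $x,y,\xi,\eta$,
$$\Lambda^{-1}N\le\sum_k\big(\sigma_k(x)\cdot\xi+\sigma_k(y)\cdot\eta\big)^2\le\Lambda N,\qquad N=|\xi+\Pi\eta|^2+d(x,y)^{2\alpha}|\eta|^2.\tag{1.4}$$
Thus the velocity has size $1$, its increments have size $d(x,y)^\alpha$, and the two are jointly non-degenerate.

Unless stated otherwise, the constants $c,C>0$ and those implicit in $\asymp$ depend only on $M$, $\alpha$ and $\Lambda$. They never depend on $\kappa$.

**Theorem 1.2.** *Let $M$ be closed and assume (1.4). For all $f\in L^2(M)$ and $r\in(0,1]$, the following hold.*

(i) *At the time $t=T(r)$,*
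$$c\,S_r(f)\le\|f\|^2-\mathbb E\|\theta_t\|^2\le C\,S_r(f).\tag{1.5}$$

(ii) *For every $t\ge0$,*
$$\mathbb E\|\theta_t-\bar f\|^2\le Ce^{-ct}\|f-\bar f\|^2.\tag{1.6}$$
*For $t\ge1$, the random operator $f\mapsto\theta_t-\bar f$ is Hilbert–Schmidt, and its squared Hilbert–Schmidt norm has expectation at most $Ce^{-ct}$.*

(iii) *For every $t>0$,*
$$\mathbb E\,S_r(\theta_t)\le \frac Ct\,T(r)\,\|f-\bar f\|^2.\tag{1.7}$$
*The factor $1/t$ cannot be replaced by a function that is integrable near $0$.*

(iv) *We have*
$$\int_0^\infty\mathbb E\,S_r(\theta_t)\,dt\asymp\int_0^{T(r)}\mathbb E\|\theta_t-\bar f\|^2dt.\tag{1.8}$$

By (1.5), every non-constant datum loses, in every time interval $[0,t]$, an amount of energy that stays bounded below as $\kappa\to0$. Estimate (1.7) bounds $\theta_t$ in the endpoint space $B^{1-\alpha}_{2,\infty}(M;L^2(\Omega))$, uniformly in $\kappa$. Multiplying $\mathbb E S_r(\theta_t)\le C\min(1,r^{2-2\alpha}/t)\|f\|^2$ by $r^{-1-2s}$ and integrating in $r$ gives
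$$\mathbb E\|\theta_t\|_{H^s}^2\le C_s\,t^{-s/(1-\alpha)}\|f\|^2,\qquad 0<s<1-\alpha,\quad 0<t\le1.$$
By convexity, these bounds pass to every weak limit of $\theta_t$ as $\kappa\to0$.

For isotropic noise on $\mathbb R^n$, [DGP, Theorem 1.3] bounds $\mathbb E\|\theta_t\|^2_{H^{1-\alpha-\delta}}$ by $C_\delta t^{-1/(1-\alpha)-\delta}\|f\|^2$, and gives an exact time-integrated identity at the endpoint. For homogeneous noise on the torus, [R2] proves a time-integrated bound with logarithmic losses. An endpoint bound at a fixed time is left open in [R2, Remark 1.5]. Those papers also cover noises that we do not: compressible ones in [DGP], and degenerate shears in [R2].

**Example 1.3.** Let $(\sigma_k)$ be an orthonormal basis of a Hilbert space $\mathcal H$ of divergence-free fields that embeds continuously in $C^\alpha$. Suppose that every smooth divergence-free $v$ supported in a sufficiently small ball lies in $\mathcal H$, with $\|v\|_{\mathcal H}\le C\|v\|_{H^{n/2+\alpha}}$. Then (1.4) holds.

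The divergence-free fields in $H^{n/2+\alpha}$ form such a space, and give the Kraichnan noise of an arbitrary closed manifold. Condition (1.4) persists if each $\sigma_k$ is multiplied by an arbitrary number in $[1,2]$. Even on the torus, this in general destroys homogeneity.

We next allow walls. Let $M$ be a domain and $\delta(x)=\operatorname{dist}(x,\partial M)$. The no-slip counterpart of (1.4) is
$$\sum_k\big(\sigma_k(x)\cdot\xi+\sigma_k(y)\cdot\eta\big)^2\asymp\delta(x)^{2\alpha}|\xi+\eta|^2+|x-y|^{2\alpha}|\eta|^2\quad\text{when }|x-y|\le\tfrac12\delta(x),\tag{1.9}$$
with comparison constant $\Lambda$.

**Theorem 1.4.** *Let $M$ be a bounded Lipschitz domain and assume (1.9). Then (1.6) holds, and for $r\in(0,1]$,*
$$\int_0^\infty\mathbb E\,S_r(\theta_t)\,dt\le C\,T(r)\,\|f-\bar f\|^2.\tag{1.10}$$

In a domain we prove only these upper bounds. Enhanced dissipation in domains was obtained in [FGL] along a sequence of noises concentrating at small scales. Here the noise is fixed and the bounds are uniform in $\kappa$.

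**Example 1.5 (Example 1.3 with walls).** Let $(\sigma_k)$ be an orthonormal basis of the closure in $H^{n/2+\alpha}(\mathbb R^n)$ of the divergence-free fields in $C_c^\infty(M)$. Then (1.9) holds.

Both effects are in fact local. They occur in a turbulent patch, whatever the noise does elsewhere.

**Theorem 1.6.** *Let $U\subset M$ be open and $Z\subset U$ compact, and assume (1.4) only for $x,y\in U$. Define $S_r^Z$ as $S_r$, with $x$ restricted to $Z$. There are $r_0,C>0$, depending also on $U$ and $Z$, such that for $r\le r_0$,*
$$S_r^Z(f)\le C\big(\|f\|^2-\mathbb E\|\theta_{CT(r)}\|^2\big),\qquad\int_0^\infty\mathbb E\,S_r^Z(\theta_t)\,dt\le C\,T(r)\|f-\bar f\|^2.$$

### 1.2 Application: the Obukhov–Corrsin law

Let $\bar f=0$, and add to (1.1) a source $f\,dB_t$, where $B$ is an independent Brownian motion. The stationary mean of a quadratic observable is then its integral over time along the unforced solution (see [R2, Section 1.2]). The next theorem therefore describes the stationary scalar. Let $(e_j)$ be an orthonormal basis with $-\Delta e_j=\lambda_je_j$, and set $\mu_j=\int_0^\infty\mathbb E\langle\theta_t,e_j\rangle^2dt$.

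**Theorem 1.7.** *Let $M$ be closed and assume (1.4). There is $L>1$, and for each non-zero $f$ with $\bar f=0$ there is $r_f\in(0,1]$, both independent of $\kappa$, such that the following hold.*

(i) *For $r\le r_f$,*
$$\int_0^\infty\mathbb E\,S_r(\theta_t)\,dt\asymp\frac{r^2}{\kappa+r^{2\alpha}}\,\|f\|^2.$$

(ii) *For $\max(L,1/r_f)\le k\le\kappa^{-1/(2\alpha)}$,*
$$\sum_{k/L\le\sqrt{\lambda_j}\le Lk}\mu_j\asymp k^{-2(1-\alpha)}\|f\|^2.$$

For homogeneous noises on the torus, [R2, Theorem 1.6] gives a version of (ii) with logarithmic corrections, both in the width of the shell and in the bounds.

The proofs rest on one observation. Under (1.4) alone, De Giorgi–Nash theory gives the two-point function only an unspecified Hölder exponent. However, (1.3) requires only the *size* of the two-point heat kernel, and that size is stable under bounded changes of the coefficients. Harnack inequalities were applied to the homogeneous Kraichnan operators in [H], and weighted Poincaré inequalities in [R1].

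Section 2 proves Proposition 1.1 and studies a model for the two-point motion. The theorems and examples are proved in Section 3.

## 2. The two-point motion and its Dirichlet form

For $F\in H^1(M\times M)$, set
$$\Gamma(F)=\kappa|\nabla F|^2+\frac12\sum_k\big(\sigma_k(x)\cdot\nabla_xF+\sigma_k(y)\cdot\nabla_yF\big)^2,\qquad\mathcal E(F,F)=\iint\Gamma(F)\,dx\,dy.$$
For fixed $\kappa>0$ this Dirichlet form is uniformly elliptic. Its semigroup $P_t$ therefore has a symmetric kernel $p_t(u,v)$, which is bounded and continuous for each $t>0$.

**Proof of Proposition 1.1.** Let $\theta$ and $\tilde\theta$ solve (1.1) with data $f$ and $g$ and the same noise, and put $G_t(x,y)=\mathbb E[\theta_t(x)\tilde\theta_t(y)]$. By (1.2), $G$ is square integrable in time with values in $H^1(M\times M)$.

Apply Itô's formula to $\langle\theta_t,\varphi\rangle\langle\tilde\theta_t,\psi\rangle$. Since $\sigma_k\cdot\nabla$ is antisymmetric, the covariation term equals
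$$-\frac12\sum_k\Big(\langle\sigma_k\cdot\nabla\theta,\varphi\rangle\langle\tilde\theta,\sigma_k\cdot\nabla\psi\rangle+\langle\theta,\sigma_k\cdot\nabla\varphi\rangle\langle\sigma_k\cdot\nabla\tilde\theta,\psi\rangle\Big)dt.$$
Taking expectations gives $\frac d{dt}\langle G_t,\varphi\otimes\psi\rangle=-\mathcal E(G_t,\varphi\otimes\psi)$. Tensor products span a dense subspace of $H^1(M\times M)$, so $G_t=P_t(f\otimes g)$.

In particular, $G_t$ is bounded and continuous for $t>0$. Testing it against normalized indicators of $\{d(x,y)<\varepsilon\}$ and letting $\varepsilon\to0$ gives $\mathbb E\langle\theta_t,\tilde\theta_t\rangle=\int G_t(x,x)\,dx$. Define
$$q_t(y,y')=\int_Mp_t\big((x,x),(y,y')\big)\,dx.\tag{2.1}$$
This kernel is symmetric because $\mathcal E$ is invariant under exchange of the two variables. By the semigroup property,
$$\mathbb E\langle\theta_{s+t},\tilde\theta_{s+t}\rangle=\mathbb E\iint q_t(y,y')\,\theta_s(y)\tilde\theta_s(y')\,dy\,dy'.\tag{2.2}$$
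Take $s=0$ and $g\equiv1$. Then $\tilde\theta\equiv1$, and conservation of the mean shows that $q_t$ has marginals equal to $1$. Taking $g=f$ now gives (1.3). $\square$

By (1.2) and (1.3), $D_t(f)$ is non-decreasing in $t$ and is at most $\|f-\bar f\|^2$. Integrating (1.3) in $s$ gives
$$\int_0^\infty\mathbb E\,D_t(\theta_s)\,ds\le t\,\|f-\bar f\|^2.\tag{2.3}$$

We shall use the following standard heat kernel bounds; see [St1, St2], [HS], [SC, Chapter 5] and, for (2.6), [BaGK]. Consider a Dirichlet form $\int\Gamma(F)$ on a manifold without boundary, with measurable, symmetric, locally uniformly elliptic coefficients. Its intrinsic distance is
$$\rho(u,v)=\sup\{F(u)-F(v):\Gamma(F)\le1\text{ a.e.}\}.$$
For continuous coefficients this is the associated Riemannian distance. Let $B(u,R)$ denote its balls and $V(u,R)$ their volumes.

**Theorem 2.1.** *Suppose that $\rho$ is complete and that, for all $u$, all $F$ and all $R\le R_0\le\infty$,*
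$$V(u,2R)\le C_1V(u,R),\qquad\inf_{b\in\mathbb R}\int_{B(u,R)}(F-b)^2\le C_1R^2\int_{B(u,C_1R)}\Gamma(F).\tag{2.4}$$
*Then there is $K\ge1$, depending only on $C_1$, such that for $\sqrt t\le R_0/K$,*
$$p_t(u,v)+t|\partial_tp_t(u,v)|\le\frac K{V(u,\sqrt t)}\exp\Big(-\frac{\rho(u,v)^2}{Kt}\Big).\tag{2.5}$$
*Moreover, the Dirichlet heat kernel of $B=B(u,K\sqrt t)$ satisfies*
$$p_t^B(v,v')\ge\frac1{K\,V(u,\sqrt t)},\qquad v,v'\in B(u,\sqrt t/K).\tag{2.6}$$

Near the diagonal we use the variables $x$ and $h=y-x$. Put $\ell=\kappa^{1/(2\alpha)}$. For $m>0$, the model form on $\mathbb R^{2n}$ with Lebesgue measure is
$$\Gamma_m(F)=m^2|\nabla_xF|^2+(\ell+|h|)^{2\alpha}|\nabla_hF|^2.$$
Given a center $u_0=(x_0,h_0)$, write
$$A=\ell+|h_0|,\qquad\phi(s)=\frac s{(A+s)^\alpha},\qquad Q(s)=\{|x-x_0|<m\phi(s),\ |h-h_0|<s\}.$$
We have $L^{1-\alpha}\phi(s)\le\phi(Ls)\le L\phi(s)$ for $L\ge1$. If $h_0=0$, then $\phi(r)\asymp\sqrt{T(r)}$.

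**Lemma 2.2.** *Let $\Gamma'$ have measurable coefficients and satisfy $\Lambda_1^{-1}\Gamma_m\le\Gamma'\le\Lambda_1\Gamma_m$. Then its balls satisfy*
$$Q(s/C)\subset B(u_0,\phi(s))\subset Q(Cs),\tag{2.7}$$
*and (2.4) holds with $R_0=\infty$. The constants depend only on $n$, $\alpha$ and $\Lambda_1$.*

*Proof.* Comparable forms have comparable intrinsic distances, so we may take $\Gamma'=\Gamma_m$.

In the variable $h$, the length element is $(\ell+|h|)^{-\alpha}|dh|$. A curve from $h_0$ that reaches Euclidean distance $s$ has length at least $\phi(s)$. Conversely, consider a segment of Euclidean length $s$ starting at $h_0$. If $s\le A/2$, then $\ell+|h|\ge A/2$ along it. If $s>A/2$, its length is at most $\int_{-s/2}^{s/2}|\tau|^{-\alpha}d\tau$. In both cases its length is at most $C\phi(s)$. Hence
$$\rho(u_0,(x,h))\asymp|x-x_0|/m+\phi(|h-h_0|).$$
This gives (2.7), completeness and volume doubling.

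Variances are subadditive over product measures. By the Euclidean Poincaré inequality in $x$ and by (2.7), it remains to show that
$$\inf_b\int_{|h-h_0|<s}(F-b)^2dh\le C\phi(s)^2\int_{|h-h_0|<5s}(\ell+|h|)^{2\alpha}|\nabla F|^2dh.\tag{2.8}$$
For $s\le A/2$ this follows from the Euclidean inequality.

For $s>A/2$ we combine a Hardy inequality with a local Poincaré inequality. This is the Lyapunov function method of [BBCG], used for time-changed processes in [CW]. The function $w=|h|^{-n/2}$ satisfies $-\operatorname{div}(|h|^2\nabla w)=\frac{n^2}4w$, which gives
$$\frac{n^2}4\int g^2\le\int|h|^2|\nabla g|^2\quad\text{for compactly supported }g.$$
Apply this to $g=\chi\,(F-b)$, where $\chi=1$ on $\{|h|\le3s/2\}$, $\chi=0$ on $\{|h|\ge3s\}$ and $|\nabla\chi|\le C/s$. Let $b$ be the mean of $F$ on the annulus $\{3s/2<|h|<3s\}$, which is connected since $n\ge2$. The Poincaré inequality on this annulus then yields
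$$\int_{|h|<3s}(F-b)^2\le C\int_{|h|<3s}|h|^2|\nabla F|^2\le Cs^{2-2\alpha}\int_{|h|<3s}(\ell+|h|)^{2\alpha}|\nabla F|^2.$$
Finally, $s^{1-\alpha}\le C\phi(s)$ and $\{|h-h_0|<s\}\subset\{|h|<3s\}\subset\{|h-h_0|<5s\}$. This proves (2.8). $\square$

## 3. Proofs

All our statements are unchanged when a constant is added to $f$. We therefore assume $\bar f=0$ and write $e(t)=\mathbb E\|\theta_t\|^2$.

On a closed manifold we fix a finite atlas of charts with bounded derivatives in which the volume is Lebesgue measure. Such a chart is obtained from any chart by replacing the first coordinate with the integral of the volume density in that coordinate.

In these charts, parallel transport of covectors is the identity up to an error $O(|h|)$. In the variables $(x,h)$, the covectors $\xi=\nabla_xF$ and $\eta=\nabla_yF$ become $\xi=\nabla_xF-\nabla_hF$ and $\eta=\nabla_hF$. Since $|h|^2\le C|h|^{2\alpha}$ and $\kappa\le1$, condition (1.4) gives
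$$\Gamma(F)\asymp|\nabla_xF|^2+(\kappa+|h|^{2\alpha})|\nabla_hF|^2\asymp\Gamma_1(F)\tag{3.1}$$
whenever both points lie in the same chart.

The proof of Theorem 1.2(i) uses three lemmas. The first collects elementary properties of $S_r$.

**Lemma 3.1.** *Let $r\in(0,1]$.*

(a) *$S_r(g)\le C\|g-\bar g\|^2$.*

(b) *If $r\ge r_0$, then $\|g-\bar g\|^2\le C(r_0)S_r(g)$.*

(c) *If $M$ is closed, then $S_{Lr}(g)\le CL^CS_r(g)$ for $L\ge1$.*

*Proof.* Part (a) is immediate.

For (b), cover $M$ by finitely many non-empty open subsets of diameter less than $r_0$. On each of them, the variance of $g$ is at most $C(r_0)S_r(g)$. Since $M$ is connected, the means can be compared along chains of overlapping sets.

For (c), let $d(x,y)<3s/2$ with $s\le\operatorname{diam}M+1$. The ball of radius $s/4$ about a midpoint of $x$ and $y$ has volume at least $cs^n$, and its points $z$ are within distance $s$ of both $x$ and $y$. Average the inequality
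$$(g(x)-g(y))^2\le2(g(x)-g(z))^2+2(g(z)-g(y))^2$$
over this ball and integrate in $x$ and $y$. We obtain $S_{3s/2}\le CS_s$. This bound is trivial for larger $s$, and iterating it proves (c). $\square$

The lower bound for $q_t$ is local, and applies to both kinds of $M$.

**Lemma 3.2.** *Take volume-preserving coordinates centered at $y\in M$. Suppose that $\Lambda_1^{-1}\Gamma_m\le\Gamma\le\Lambda_1\Gamma_m$ on the box $\{|x|<\varrho,\ |h|<\varrho\}$. There are $\varepsilon\in(0,1)$ and $c>0$, depending only on $n$, $\alpha$ and $\Lambda_1$, with the following property. If $t=T(r)$ and $\max(r,m\sqrt t)\le\varepsilon\varrho$, then*
$$q_t(y,y')\ge c\,r^{-n}\qquad\text{for }|y'|<\varepsilon r.$$

*Proof.* Extend $\Gamma$ from the box to $\mathbb R^{2n}$ by setting it equal to $\Gamma_m$ outside. Lemma 2.2 and Theorem 2.1 apply to this extension.

Let $u_0=(0,0)$. By (2.7), $B=B(u_0,K\sqrt t)\subset Q(Cr)$, and this set lies in the box if $\varepsilon$ is small. The original and the extended forms therefore have the same Dirichlet heat kernel in $B$, and $p_t\ge p_t^B$.

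By (2.7) again, $V(u_0,\sqrt t)\le C(m\sqrt t)^nr^n$ and $B(u_0,\sqrt t/K)\supset Q(r/C)$. After decreasing $\varepsilon$, (2.6) gives
$$p_t\big((x,x),(y,y')\big)\ge c\,(m\sqrt t)^{-n}r^{-n}\qquad\text{for }|x|<\varepsilon m\sqrt t,\quad|y'|<\varepsilon r.$$
Integrating over these $x$ in (2.1) finishes the proof. $\square$

**Lemma 3.3.** *Let $M$ be closed and assume (1.4). There is $r_1\in(0,1]$ such that for $r\le r_1$ and $t=T(r)$,*
$$q_t(y,y')\ge c\,r^{-n}\qquad\text{if }d(y,y')<cr,\tag{3.2}$$
*and for all $y,y'$,*
$$q_t(y,y')+t|\partial_tq_t(y,y')|\le Cr^{-n}\exp\Big(-c\big(d(y,y')/r\big)^{2-2\alpha}\Big).\tag{3.3}$$

*Proof.* Since $\sqrt t\le r^{1-\alpha}$, (3.2) follows from (3.1) and Lemma 3.2 with $m=1$.

We next verify (2.4) on $M\times M$. By (1.4), $\Gamma$ has continuous coefficients and $\Gamma(F)\le C|\nabla F|^2$. Hence a $\rho$-ball of radius $R$ lies in a Riemannian ball of radius $CR$.

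If the center is within a fixed small distance of the diagonal and $R$ is small, the ball lies in the square of one chart. There (3.1) makes lengths comparable to those of the model, and Lemma 2.2 gives (2.4). For all other centers, $\Gamma(F)\asymp|\nabla F|^2$ on small balls, and (2.4) is classical. Thus (2.4) holds with $R_0$ and $C_1$ independent of $\kappa$. For small $r$, (2.7) also gives
$$V((x,x),\sqrt t)\asymp t^{n/2}r^n.$$

To bound $\rho$ from below, fix $x$ and consider the functions
$$F_1(y,y')=d(x,y),\qquad F_2(y,y')=\int_0^{d(y,y')}(\ell+\tau)^{-\alpha}d\tau.$$
Clearly $\Gamma(F_1)\le C$. At almost every point, the gradient $(\xi,\eta)$ of $d(y,y')$ satisfies $\xi+\Pi\eta=0$ and $|\eta|=1$. So (1.4) gives $\Gamma(F_2)\le C$. Both functions vanish at $(x,x)$. Writing $s=d(y,y')$, we get
$$\rho\big((x,x),(y,y')\big)\ge c\,d(x,y)+c\,s(\ell+s)^{-\alpha}.$$
If $s\ge r$, then
$$s(\ell+s)^{-\alpha}\ge(s/r)^{1-\alpha}\,r(\ell+r)^{-\alpha}\ge c(s/r)^{1-\alpha}\sqrt t.$$
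Insert these bounds in (2.5) and integrate in $x$, using $\int t^{-n/2}e^{-cd(x,y)^2/t}dx\le C$. This proves (3.3). $\square$

**Proof of Theorem 1.2(i).** The middle term of (1.5) is $D_t(f)$. First let $r\le r_1$. By (3.2) and Lemma 3.1(c),
$$D_t(f)\ge c\,S_{cr}(f)\ge c\,S_r(f).$$
By (3.3), a dyadic decomposition and Lemma 3.1(c),
$$D_t(f)\le C\sum_{j\ge0}2^{jn}\exp\big(-c\,2^{j(2-2\alpha)}\big)S_{2^jr}(f)\le C\,S_r(f).$$
For $r_1\le r\le1$ we have $D_{T(r_1)}(f)\le D_t(f)\le\|f\|^2$. By the previous case and Lemma 3.1(a),(b), both $D_t(f)$ and $S_r(f)$ are then comparable to $\|f\|^2$. $\square$

**Proof of Theorem 1.2(ii).** Since $T(1)\le1$, part (i) and Lemma 3.1(b) give the Poincaré inequality $D_1(g)\ge c\|g-\bar g\|^2$. By (1.3), $e(s+1)\le(1-c)e(s)$ for every $s\ge0$. As $e$ is non-increasing, (1.6) follows.

Let $t_1=r_1^2/2$, so that $t_1\le T(r_1)$. Let $\theta^j$ be the solution with datum $e_j$. By (2.2), $q_{t_1}$ is a positive semidefinite kernel. Mercer's theorem and (3.3) give
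$$\sum_j\mathbb E\|\theta^j_{t_1}\|^2=\int q_{t_1}(y,y)\,dy\le C.$$
Applying $e(s+1)\le(1-c)e(s)$ from time $t_1$ on to each non-constant $e_j$ proves the Hilbert–Schmidt bound. $\square$

**Proof of Theorem 1.2(iii).** Every $\tau\le t_1$ equals $T(r')$ for some $r'\le r_1$. By (3.3) and Schur's test, the operator with kernel $\partial_\tau q_\tau$ has norm at most $C/\tau$ on $L^2(M)$.

Given $s>0$, take $\tau=\min(s,t_1)$ and differentiate (2.2), started at time $s-\tau$. Together with (1.6), this gives
$$|e'(s)|\le C\tau^{-1}e(s-\tau)\le Cs^{-1}\|f\|^2.$$
By part (i) and (1.3),
$$\mathbb E\,S_r(\theta_t)\asymp e(t)-e(t+T(r)).\tag{3.4}$$
The last two displays prove (1.7).

Suppose now that (1.7) held with $1/t$ replaced by a function $w(t)$ that is integrable near $0$. Integrate (3.4) over $[0,\tau]$, divide by $T(r)$ and let $r\to0$. We find
$$\|f\|^2-e(\tau)\le C\|f\|^2\int_0^\tau w(t)\,dt.$$
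The operator with kernel $q_\tau$ is compact, so by (2.2), $e(\tau)\to0$ along the data $f=e_j$. Hence $C\int_0^\tau w\ge1$ for every $\tau>0$, a contradiction. $\square$

**Proof of Theorem 1.2(iv).** Integrate (3.4) over $t\in(0,\infty)$. By (1.6), the right side integrates to $\int_0^{T(r)}e(t)\,dt$. $\square$

For Theorem 1.4 we must pass from the interior to the wall. Given $L\ge1$, define $S_r^\circ$ as $S_r$, with $x$ restricted to $\{\delta(x)\ge Lr\}$.

**Lemma 3.4.** *Let $M$ be a bounded Lipschitz domain. There are $\gamma\in(0,1)$ and $r_0,C>0$, depending on $M$ and $L$, such that for $r\le r_0$,*
$$S_{r/2}(g)^{1/2}\le C\sum_{j\ge0}S^\circ_{\gamma^jr}(g)^{1/2}.$$

*Proof.* By the uniform cone property, there are a finite open cover $(U_i)$ of $\overline M$, unit vectors $\nu_i$ and constants $c_0,\tau_0\in(0,1)$ with the following property. For $x\in M\cap U_i$ and $0<\tau\le\tau_0$, the Euclidean ball of center $x+\tau\nu_i$ and radius $c_0\tau$ lies in $M$.

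Put $H=(L+1)/c_0$ and $\gamma=1-1/(2H)$. Choose $r_0\le\tau_0/H$ so small that any two points of $M$ at distance less than $r_0$ lie in a common $U_i$.

Fix $i$ and set $s_j=\gamma^jr$. For $x\in M\cap U_i$, let $g_j(x)$ be the mean of $g$ over the ball $B_j(x)$ of center $x+Hs_j\nu_i$ and radius $s_j/4$. Then $g_j\to g$ in $L^2(M\cap U_i)$.

If $y\in B_j(x)$ and $y'\in B_{j+1}(x)$, then $\delta(y)\ge Ls_j$ and $|y-y'|<s_j$. Jensen's inequality and Fubini's theorem give
$$\|g_j-g_{j+1}\|^2_{L^2(M\cap U_i)}\le C\,S^\circ_{s_j}(g).$$
Similarly, if $|x-x'|<r/2$, then any points of $B_0(x)$ and $B_0(x')$ are at distance less than $r$. Therefore
$$r^{-n}\iint_{x,x'\in M\cap U_i,\ |x-x'|<r/2}(g_0(x)-g_0(x'))^2\,dx\,dx'\le C\,S_r^\circ(g).$$
Write $g=g_0+\sum_j(g_{j+1}-g_j)$, use the triangle inequality, and sum over $i$. $\square$

**Proof of Theorem 1.4.** Fix $y\in M$, and put $\varrho=\delta(y)/4$ and $m^2=\kappa+\delta(y)^{2\alpha}$. By (1.9), $\Gamma\asymp\Gamma_m$ on $\{|x-y|<\varrho,\ |h|<\varrho\}$, uniformly in $y$. For $r\le\delta(y)$,
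$$m\sqrt{T(r)}=r\Big(\frac{\kappa+\delta(y)^{2\alpha}}{\kappa+r^{2\alpha}}\Big)^{1/2}\le\delta(y)^\alpha r^{1-\alpha}.$$
So Lemma 3.2 applies at scale $r/\varepsilon$ whenever $\delta(y)\ge Lr$, provided that $L$ is a large enough constant. It gives
$$S_r^\circ(g)\le C\,D_{T(r/\varepsilon)}(g).$$
By (2.3),
$$\int_0^\infty\mathbb E\,S_r^\circ(\theta_t)\,dt\le C\,T(r)\|f\|^2.$$
Now use Lemma 3.4, Minkowski's inequality in $L^2(dt\otimes\mathbb P)$, and the bound $T(\gamma^jr)\le\gamma^{j(2-2\alpha)}T(r)$. This proves (1.10) for $r\le r_0/2$.

Lemma 3.1(b) then gives $\int_0^\infty e(t)\,dt\le C_0\|f\|^2$. By Lemma 3.1(a), (1.10) extends to all $r\le1$.

Since $e$ is non-increasing, $e(2C_0)\le\frac12\|f\|^2$. In other words, $D_{2C_0}(g)\ge\frac12\|g-\bar g\|^2$ for every $g$. By (1.3), $e(s+2C_0)\le\frac12e(s)$, and (1.6) follows. $\square$

**Proof of Theorem 1.6.** The comparison (3.1) holds on a box of fixed size around each point of $Z$. For small $r$, Lemma 3.2 with $m=1$ therefore gives $S_r^Z(g)\le C\,D_{CT(r)}(g)$. The two assertions follow from (1.3) and (2.3). $\square$

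**Proof of Examples 1.3 and 1.5.** In both examples, let $\mathcal H$ be the Hilbert space with basis $(\sigma_k)$. The sum in (1.4) or (1.9) is the squared norm of the following functional on $\mathcal H$:
$$J(v)=v(x)\cdot(\xi+\Pi\eta)+\big(v(y)\cdot\eta-v(x)\cdot\Pi\eta\big),$$
where $\Pi$ is the identity in a domain. The upper bounds follow from the embedding $\mathcal H\subset C^\alpha$. In Example 1.5 we also use that the fields vanish outside $M$, so that $|v(x)|\le C\delta(x)^\alpha\|v\|_{\mathcal H}$.

For the lower bounds, take a smooth divergence-free field on $\mathbb R^n$ that is supported in the unit ball and does not vanish at $0$. Rotate and rescale it in a volume-preserving chart. For any point $z$, unit vector $\nu$ and admissible radius $s$, we obtain $v\in\mathcal H$, supported in the open ball of radius $s$ about $z$, with
$$v(z)=s^\alpha\nu,\qquad\|v\|_{\mathcal H}\le C.$$
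The admissible radii are $s\le s_0$ on a closed manifold, for a fixed $s_0>0$, and $s\le\delta(z)$ in a domain.

First take $z=y$, with $s=\min(d(x,y),s_0)$ or $s=|x-y|$, respectively. Then $v(x)=0$, so $\|J\|\ge c\,d(x,y)^\alpha|\eta|$. Next take $z=x$, with $s=s_0$ or $s=\delta(x)$, respectively. This gives
$$\|J\|\ge c\,s^\alpha|\xi+\Pi\eta|-C\,d(x,y)^\alpha|\eta|.$$
The two inequalities together give the required lower bounds. $\square$

**Proof of Theorem 1.7.** (i) By (1.5), for $t\le T(r)$,
$$\|f\|^2\ge e(t)\ge\|f\|^2-C\,S_r(f).$$
Since $S_r(f)\to0$ as $r\to0$, we can choose $r_f$ so that $C\,S_r(f)\le\frac12\|f\|^2$ for $r\le r_f$. The claim follows from (1.8).

(ii) The heat kernel of $M$ satisfies two-sided Gaussian bounds. The argument for Theorem 1.2(i) therefore also gives, for $r\le1$,
$$S_r(g)\asymp\langle g,g-e^{r^2\Delta}g\rangle\asymp\sum_j\min(1,r^2\lambda_j)\langle g,e_j\rangle^2.$$
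Normalize $\|f\|=1$ and set $\Psi(r)=\sum_j\min(1,r^2\lambda_j)\mu_j$. By (1.8), $\Psi(r)\le Cr^{2-2\alpha}$ for all $r\le1$. By (i), $\Psi(1/k)\ge ck^{2\alpha-2}$ for $1/r_f\le k\le\kappa^{-1/(2\alpha)}$.

Let $\Sigma$ be the sum in (ii). Then $\Sigma\le\Psi(L/k)$, which is the upper bound. Separating the modes below and above the shell gives
$$\Psi(1/k)\le\Sigma+L^{-2}\Psi(L/k)+\Psi\big(1/(Lk)\big)\le\Sigma+C\big(L^{-2\alpha}+L^{2\alpha-2}\big)k^{2\alpha-2}.$$
For a large constant $L$, this is the lower bound. $\square$
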